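\documentclass[10pt,notitlepage]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Os}{\Omega^{spin}}
\newcommand{\br}[1]{\langle#1\rangle}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sign}{Sign}
\DeclareMathOperator{\spin}{spin}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{The abelianization of the level $d$ mapping class group and spin bordism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For all $g\ge3$ and $d\ge2$, we prove that mapping tori identify the abelianization of the level $d$ mapping class group of a genus $g$ surface with one boundary component with the third spin bordism group of $H_1(\Sigma_g;\Z_d)$. We also give the cyclic summands of the abelianization for closed surfaces and for any number of boundary components. This includes the case $4\mid d$, which was left open by Sato and Putman.
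\end{abstract}
\tableofcontents

\section{Introduction}
Fix integers $g\ge3$, $r\ge0$ and $d\ge2$, and put $n:=2g$. Homology has integer coefficients unless others are shown. Let $\Sigma_{g,r}$ be a compact connected oriented surface of genus $g$ with $r$ boundary circles, and let $\M_{g,r}$ be its mapping class group relative to the boundary. The index $r=0$ is often omitted. Put $H:=H_1(\Sigma_g)$ and $V_d:=H/dH$, and choose a symplectic basis $\{A_i,B_i\}$ of $H$. Capping the boundary with disks gives an action of $\M_{g,r}$ on $H$, and so a surjection $\rho:\M_{g,r}\to\Sp(2g;\Z)$.

For a subgroup $\Gamma\subset\Sp(2g;\Z)$, write $\M_{g,r}(\Gamma):=\rho^{-1}(\Gamma)$. The trivial subgroup gives the Torelli group $\I_{g,r}$. The congruence subgroup $\Gamma_g[d]$, which consists of the matrices acting trivially on $V_d$, gives the level $d$ mapping class group $\M_{g,r}[d]$. Our purpose is to compute $H_1(\M_{g,r}[d])$ for all $g\ge3$, $r$ and $d$.

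McCarthy \cite{McC} and Hain \cite{Hain} showed that $H_1(\M_{g,r}(\Gamma))$ is finite when $\Gamma$ has finite index. This fails in genus 2 \cite{McC}. Farb \cite[Problem 5.23]{Farb} asked for the value of this group when $\Gamma=\Gamma_g[d]$. For $r\le1$, the case of odd $d$ was solved by Sato \cite{Sato08} and Putman \cite{Put08}, and up to 2-torsion by Perron \cite{Perron}. The case $d=2$ is the main theorem of \cite{Sato08}.

For other even $d$, the difficulty lies in the five-term exact sequence
\begin{equation}\label{five}
H_2(\M_{g,r}(\Gamma))\to H_2(\Gamma)\xrightarrow{\delta}H_1(\I_{g,r})_\Gamma\xrightarrow{\iota}H_1(\M_{g,r}(\Gamma))\to H_1(\Gamma)\to0.
\end{equation}
For $r\le1$, Johnson \cite{J85} described $H_1(\I_{g,r})$ as an extension of a lattice $\Lambda_{g,r}$ by a space $B^2_{g,r}$ of Boolean polynomials. When $\Gamma=\Gamma_g[d]$ with $d$ even, the work of Sato \cite{Sato10} and the mod $d$ Johnson homomorphism \cite{BFP,Perron,Sato10} detect everything except the constant polynomial $1$. Sato asked whether $\iota(1)$ always vanishes; see \cite[Section 1]{Put12}. Putman \cite{Put12} proved that it does if $g\ge5$ and $4\nmid d$, and so described the abelianization as an extension in those cases. The case $4\mid d$ is recorded as open in \cite{Put08}.

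The sections are arranged as follows. Section \ref{sec:known} collects the earlier computations that we use. Section \ref{sec:tori} studies the spin bordism class of a mapping torus. In Section \ref{sec:kernel} we answer Sato's question by combining the Rochlin invariant with a theorem of Deligne \cite{Del}. The main theorem is proved in Section \ref{sec:main}, and the cyclic summands are found in Section \ref{sec:cyclic}.

To state the main theorem, let $\Os_3(V_d)$ be the third spin bordism group of $K(V_d,1)$. Its elements are classes $[M,s,u]$, where $(M,s)$ is a closed spin 3-manifold and $u\in\Hom(H_1(M),V_d)$. Fix a spin structure $\sigma$ on $\Sigma_g$. The mapping torus of $\varphi\in\M_{g,1}[d]$ defines a class $\eta_\sigma(\varphi)\in\Os_3(V_d)$; see Subsection \ref{sub:eta}. This construction is due to Heap \cite{Heap} on the Torelli group. Sato \cite{Sato08} extended it to level 2, where his results imply that it is injective on the abelianization. Let
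\[
L_g:=\{[\Sigma_g\times S^1,\sigma\times s,u_x]\mid s\in\spin(S^1),\ x\in V_d\}\subset\Os_3(V_d),
\]
where $\spin(\cdot)$ denotes the set of spin structures, and $u_x$ is the reduction mod $d$ on $H$ and sends $[S^1]$ to $x$.

\begin{theorem}\label{thm:main}
For all $g\ge3$ and $d\ge2$, the set $L_g$ is a subgroup, and $\eta_\sigma$ induces isomorphisms
\[
H_1(\M_{g,1}[d])\cong\Os_3(V_d),\qquad H_1(\M_g[d])\cong\Os_3(V_d)/L_g.
\]
These are isomorphisms of $\M_{g,1}$-modules for the action \eqref{action} below.
\end{theorem}

The next theorem lists the underlying abelian groups. Its lines for odd $d$ and $r\le1$, and the case $(d,r)=(2,1)$, are the earlier results quoted above.

\begin{theorem}\label{thm:cyclic}
Let $g\ge3$, $d\ge2$ and $n=2g$. Then
\begin{align*}
H_1(\M_{g,1}[d])&\cong
\begin{cases}
\Z_d^{n+\binom n2+\binom n3}&\text{if $d$ is odd},\\
\Z_{4d}^{n}\oplus\Z_{2d}^{\binom n2}\oplus\Z_d^{\binom n3}&\text{if }d\equiv2\bmod4,\\
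\Z_{2d}^{n}\oplus\Z_d^{\binom n2+\binom n3}\oplus\Z_2^{n+\binom n2}&\text{if }d\equiv0\bmod4,
\end{cases}\\
H_1(\M_g[d])&\cong
\begin{cases}
\Z_d^{\binom n2+\binom n3}&\text{if $d$ is odd},\\
\Z_{4d}^{n}\oplus\Z_{2d}^{\binom n2-1}\oplus\Z_d^{\binom n3-n+1}&\text{if }d\equiv2\bmod4,\\
\Z_{2d}^{n}\oplus\Z_d^{\binom n2+\binom n3-n}\oplus\Z_2^{n+\binom n2-1}&\text{if }d\equiv0\bmod4.
\end{cases}
\end{align*}
For $r\ge1$, we have $H_1(\M_{g,r}[d])\cong H_1(\M_{g,1}[d])\oplus(\Z_d^n\oplus\Z_{\gcd(2,d)})^{r-1}$.
\end{theorem}

Both theorems rest on the following one, which is not limited to principal congruence subgroups.

\begin{theorem}\label{thm:kernel}
Let $g\ge3$ and $r=0,1$, and let $\Gamma\subset\Sp(2g;\Z)$ have finite index.
\begin{enumerate}
\item[(1)] We have $\iota(1)=0$ and $4\Ker\iota=0$.
\item[(2)] If $\Gamma\subset\Gamma_g[2]$, then $\Ker\iota=\br1\cong\Z_2$, and there is an exact sequence
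\[
0\to(\Lambda_{g,r})_\Gamma\oplus B^2_{g,r}/\br1\to H_1(\M_{g,r}(\Gamma))\to H_1(\Gamma)\to0.
\]
\item[(3)] If $\Gamma\subset\Gamma_g[4]$, this sequence of abelian groups splits.
\end{enumerate}
\end{theorem}

The equality $\Ker\iota=\br1$ is false for general $\Gamma$ (Proposition \ref{prop:example}), and we do not determine $\Ker\iota$ in that generality. Subsection \ref{sub:cons} derives consequences for signatures of surface bundles, Picard groups and residual finiteness.

The link between $\iota(1)$ and the divisibility of the Hodge class is due to Putman \cite{Put12}. Funar and Pitsch \cite{FP} used Deligne's theorem to find the image of $H_2(\Gamma_g[2])$ in $H_2(\Sp(2g;\Z))$. Krannich and Randal-Williams \cite{KRW} used it to show that certain mapping class groups of high-dimensional manifolds are not residually finite, and our proof that $\iota(1)=0$ is a two-dimensional relative of their argument.

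\section{The abelianizations of the congruence subgroups and the Torelli group}\label{sec:known}
This section states the known computations and draws two lemmas from them. The Dehn twist along a simple closed curve $C$ is written $t_C$.

\subsection{Results of Mennicke, Sato and Johnson}
By Mennicke \cite{Men}, $\Gamma_g[d]$ is the normal closure in $\Sp(2g;\Z)$ of the $d$-th power of the transvection along $A_1$. Hence
\begin{equation}\label{gens}
\M_{g,1}[d]\text{ is generated by }\I_{g,1}\text{ and the }t_C^d\text{ with $C$ non-separating.}
\end{equation}

\begin{theorem}[Sato \cite{Sato08,Sato10}]\label{thm:sato}
The group $H_1(\Gamma_g[d])$ is $\Z_d^{n+\binom n2}$ for odd $d$, and $\Z_{2d}^n\oplus\Z_d^{\binom n2}$ for even $d$. Theorem \ref{thm:cyclic} holds for odd $d$ and $r\le1$, and for $(d,r)=(2,1)$.
\end{theorem}

Spin structures $\sigma$ on $\Sigma_g$ correspond to functions $q_\sigma:V_2\to\Z_2$ with $q_\sigma(x+y)=q_\sigma(x)+q_\sigma(y)+x\cdot y$. A simple closed curve $C$ has $q_\sigma(C)=0$ exactly when its induced spin structure bounds \cite{J80s}. For $x\in H$, let $\bar x$ be the function $\sigma\mapsto q_\sigma(x)$. Let $B^k$ be the space of functions $\spin(\Sigma_g)\to\Z_2$ that are polynomials of degree at most $k$ in the $\bar x$. Taking leading terms gives $B^k/B^{k-1}\cong\Lambda^kV_2$. Put $\omega:=\sum A_i\wedge B_i$ and $\alpha:=\sum\bar A_i\bar B_i$, and define
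\begin{align*}
\Lambda_{g,1}&:=\Lambda^3H,& B^3_{g,1}&:=B^3,& B^2_{g,1}&:=B^2,\\
\Lambda_{g,0}&:=\Lambda^3H/(\omega\wedge H),& B^3_{g,0}&:=B^3/\alpha B^1,& B^2_{g,0}&:=B^2/\br\alpha.
\end{align*}
The map $x\mapsto\omega\wedge x$ is injective modulo every prime. So $\Lambda_{g,0}$ is free of rank $\binom n3-n$, the space $\alpha B^1$ has dimension $n+1$, and $\alpha B^1\cap B^2=\br\alpha$.

\begin{theorem}[Johnson \cite{J80q,J85}]\label{thm:johnson}
For $r=0,1$, the Johnson homomorphism $\tau$ and the Birman--Craggs--Johnson homomorphism $\mu$ identify the $\Sp(2g;\Z)$-module $H_1(\I_{g,r})$ with the module of pairs in $\Lambda_{g,r}\oplus B^3_{g,r}$ whose entries have the same image in $\Lambda_{g,r}\otimes\Z_2$. This identification is compatible with $\I_{g,1}\to\I_g$. In particular, the sequence
\[
0\to B^2_{g,r}\to H_1(\I_{g,r})\xrightarrow{\tau}\Lambda_{g,r}\to0
\]
is exact. If $c$ bounds a one-holed torus with symplectic basis $a,b$, then $[t_c]=\bar a\bar b\in B^2_{g,r}$.
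\end{theorem}

\begin{lemma}\label{lem:coinv}
Let $r=0,1$.
\begin{enumerate}
\item[(1)] The products $\bar a\bar b$ with $a\cdot b=1$ span $B^2$.
\item[(2)] If $\Gamma\subset\Gamma_g[2]$, then $H_1(\I_{g,r})_\Gamma\cong(\Lambda_{g,r})_\Gamma\oplus B^2_{g,r}$.
\item[(3)] We have $(\Lambda_{g,r})_{\Gamma_g[d]}=\Lambda_{g,r}\otimes\Z_d$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The span is $\Sp(2g;\Z)$-invariant. It contains, in turn,
\begin{gather*}
\bar A_1\overline{(B_1+B_2)}+\bar A_1\bar B_1=\bar A_1\bar B_2,\qquad
\bar A_1\overline{(A_1+B_2)}+\bar A_1\bar B_2=\bar A_1,\\
\overline{A_1+B_1}+\bar A_1+\bar B_1=1.
\end{gather*}
Thus it contains all monomials of degree at most 2 in the $\bar A_i,\bar B_i$.

(2) The group $\Gamma$ acts trivially on $B^3_{g,r}$. So for any linear retraction $p:B^3_{g,r}\to B^2_{g,r}$, the map $(\tau,p\mu):H_1(\I_{g,r})\to\Lambda_{g,r}\oplus B^2_{g,r}$ is an isomorphism of $\Gamma$-modules.

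(3) Among three distinct members $x,y,z$ of the symplectic basis, one is orthogonal to the other two. Call it $x$, and let $x'$ be its dual basis element. The transvection $T$ along $x$ satisfies $(T^d-1)(x'\wedge y\wedge z)=\pm d\,x\wedge y\wedge z$. Hence $d$ kills the coinvariants. Conversely, $\Gamma_g[d]$ acts trivially on $\Lambda_{g,r}\otimes\Z_d$.
\end{proof}

\subsection{Morita's crossed homomorphism in level 2}
Morita \cite{Mor} constructed a map $k:\M_{g,1}\to\frac12\Lambda^3H$ that satisfies $k(\varphi\psi)=k(\varphi)+\varphi_*k(\psi)$ and equals $\tau$ on $\I_{g,1}$.

\begin{lemma}\label{lem:k}
We have $k(\M_{g,1}[2])\subset\Lambda^3H$. Hence for $\Gamma\subset\Gamma_g[2]$, the map $k$ induces a homomorphism $\bar k:H_1(\M_{g,1}(\Gamma))\to(\Lambda^3H)_\Gamma$ with $\bar k\iota=\tau$.
\end{lemma}
\begin{proof}
By \eqref{gens}, it suffices to treat $t^2$, where $t=t_C$ and $C$ is non-separating. Choose a curve $C'$ that crosses $C$ once, and let $H'\subset H$ be the orthogonal complement of $[C]$ and $[C']$. The element $j=(t_Ct_{C'})^3$ commutes with $t$. It acts by $-1$ on $[C]$ and $[C']$, and trivially on $H'$.

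From $jt=tj$ we get $(j-1)k(t)=(t-1)k(j)$. On $\Lambda^3H$, the operator $t-1$ has square zero and image $[C]\wedge\Lambda^2H'$, and $j$ acts on this image by $-1$. Applying $t-1$ to the equation therefore gives $-2(t-1)k(t)=0$. Thus $k(t^2)=(1+t)k(t)=2k(t)\in\Lambda^3H$.
\end{proof}

\section{Spin bordism classes of mapping tori}\label{sec:tori}
We now define $\eta_\sigma$ and evaluate two invariants of spin 3-manifolds on mapping tori. The constructions of $\theta$, $W_{\varphi,\psi}$ and $\beta$ below follow Sato \cite{Sato08}. They make sense for every $g\ge1$.

\subsection{The homomorphism $\eta_\sigma$}\label{sub:eta}
Write $\Sigma_g=\Sigma_{g,1}\cup D$ with $D$ a disk. For $\varphi\in\M_{g,1}$, let $M_\varphi$ be the mapping torus of the extension of $\varphi$ by the identity of $D$. It contains $D\times S^1$, and this gives a splitting
\[
H_1(M_\varphi)=H/(\varphi_*-1)H\oplus H_1(S^1).
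\]
For $\varphi\in\M_{g,1}[d]$, let $u_\varphi:H_1(M_\varphi)\to V_d$ be the reduction on the first summand and zero on the second.

If $\varphi\in\M_{g,1}[2]$, then $H^1(M_\varphi;\Z_2)=H^1(\Sigma_g;\Z_2)\oplus H^1(S^1;\Z_2)$. So $M_\varphi$ has a unique spin structure $\theta(\sigma)$ that restricts to $\sigma$ on the fiber and whose restriction to $D\times S^1$ extends over $D\times D^2$. For even $d$ and $\varphi\in\M_{g,1}[d]$, set
\[
\eta_\sigma(\varphi):=[M_\varphi,\theta(\sigma),u_\varphi]\in\Os_3(V_d).
\]
In this case $H^1(\Sigma_g;\Z_2)=\Hom(V_d,\Z_2)$, and for $y$ in this group we have
\begin{equation}\label{affine}
\theta(\sigma+y)=\theta(\sigma)+y\circ u_\varphi.
\end{equation}

The groups $\Os_q$ for $q=0,1,2,3$ are $\Z,\Z_2,\Z_2,0$. For odd $d$, the Atiyah--Hirzebruch spectral sequence therefore shows that the fundamental class gives an isomorphism $\Os_3(V_d)\cong H_3(V_d)$. We may then define $\eta_\sigma(\varphi)$ using any spin structure on $M_\varphi$.

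\begin{lemma}\label{lem:hom}
The map $\eta_\sigma:\M_{g,1}[d]\to\Os_3(V_d)$ is a homomorphism.
\end{lemma}
\begin{proof}
Let $W=W_{\varphi,\psi}$ be the $\Sigma_g$-bundle over a pair of pants $P\subset S^2$ with boundary $M_\varphi\amalg M_\psi\amalg-M_{\varphi\psi}$. It contains $D\times P$. So $H_1(W)$ is the sum of $H_1(P)$ and the coinvariants of $H$ under $\varphi$ and $\psi$. Hence $u_\varphi$, $u_\psi$ and $u_{\varphi\psi}$ have a common extension to $W$. This settles the case of odd $d$.

Let $d$ be even. We obtain $W$ from $\Sigma_g\times D^2$ by attaching two copies of $\Sigma_g\times(\text{1-handle})$ with gluing maps that preserve $\sigma$. Thus $\sigma$ extends to a spin structure on $W$. After changing it by an element of $H^1(P;\Z_2)$, we may assume that its restriction to $D\times P$ extends over $D\times S^2$. It then induces $\theta(\sigma)$ on all three boundary components.
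\end{proof}

An element $f\in\M_{g,1}$ induces a diffeomorphism $M_\varphi\to M_{f\varphi f^{-1}}$. It pulls $u_{f\varphi f^{-1}}$ back to $f_*\circ u_\varphi$ and, for even $d$, it pulls $\theta(\sigma)$ back to $\theta(f^*\sigma)$. By \eqref{affine}, $\eta_\sigma$ is therefore equivariant for conjugation on $\M_{g,1}[d]$ and the action
\begin{equation}\label{action}
f\cdot[M,s,u]:=[M,\ s+(f^*\sigma-\sigma)\circ u,\ f_*\circ u].
\end{equation}
For odd $d$, the term added to $s$ is to be omitted.

\subsection{The Rochlin function}
The Rochlin invariant $R(M,s)\in\Z_{16}$ is the signature of any compact spin 4-manifold with boundary $(M,s)$. For $\varphi\in\M_{g,1}[2]$, put $R_\sigma(\varphi):=R(M_\varphi,\theta(\sigma))$. By Meyer \cite{Mey}, there is a normalized integral 2-cocycle $m$ on $\Sp(2g;\Z)$ with $\Sign W_{\varphi,\psi}=m(\rho\varphi,\rho\psi)$. The proof of Lemma \ref{lem:hom} gives
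\begin{equation}\label{cob}
R_\sigma(\varphi\psi)=R_\sigma(\varphi)+R_\sigma(\psi)-m(\rho\varphi,\rho\psi)\in\Z_{16}.
\end{equation}
So $R_\sigma$ is a homomorphism on $\I_{g,1}$. It is also invariant under conjugation by $\M_{g,1}[2]$, and hence is defined on $H_1(\I_{g,1})_\Gamma$ for $\Gamma\subset\Gamma_g[2]$. Since the last term of \eqref{cob} does not involve $\sigma$, we also obtain a homomorphism
\[
\beta:H_1(\M_{g,1}[2])\to\Map(\spin(\Sigma_g),\Z_{16})/\{\text{constants}\},
\]
which sends $[\varphi]$ to the function $\sigma\mapsto R_\sigma(\varphi)$. The next lemma is known (compare \cite{Sato08,Lewis}). We include a short proof.

\begin{lemma}\label{lem:R}
\begin{enumerate}
\item[(1)] For a fixed non-separating curve $C$, the value $R_\sigma(t_C^2)$ depends only on $q_\sigma(C)$.
\item[(2)] For $b\in B^2\subset H_1(\I_{g,1})$, we have $R_\sigma(b)=8b(\sigma)$.
\end{enumerate}
\end{lemma}
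\begin{proof}
Let $X(F,\varphi)$ denote the open book with connected page $F$ and monodromy $\varphi$. A spin structure on it is determined by its restriction to $F$, because $H_1(F)$ surjects onto $H_1(X(F,\varphi))$.

Attaching $D\times D^2$ to $M_\varphi\times[0,1]$ along $D\times S^1$ gives a spin bordism from $(M_\varphi,\theta(\sigma))$ to $X(\Sigma_{g,1},\varphi)$. Its signature is zero, since the attaching circle has infinite order in homology. Hence $R_\sigma(\varphi)$ is the Rochlin invariant of this open book.

Suppose that $F'$ is $F$ with a 1-handle attached, and that $\varphi$ is supported in $F$. The cocore of the handle sweeps out a non-separating sphere in $X(F',\varphi)$, and so $X(F',\varphi)=X(F,\varphi)\#(S^1\times S^2)$. Both spin structures on $S^1\times S^2$ have Rochlin invariant zero. Therefore, if $\Sigma_{g,1}$ arises from $F$ by attaching 1-handles, then $R_\sigma(\varphi)$ depends only on $F$, $\varphi|_F$ and $\sigma|_F$. Taking for $F$ an annulus around $C$ proves (1).

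By Lemma \ref{lem:coinv}(1), it suffices to prove (2) for $b=[t_c]$, where $c$ bounds a one-holed torus $F$. By the last paragraph we may compute with $g=1$. Then $t_c$ is isotopic to the identity of the closed torus by an isotopy that rotates $D$ once. So $(M_{t_c},\theta(\sigma))$ is the product of $(\Sigma_1,\sigma)$ with the non-bounding circle. The Rochlin invariant of the 3-torus is $8$ if all three circle factors are non-bounding, and $0$ otherwise \cite[Chapter V]{Kirby}. This gives $R_\sigma(t_c)=8q_\sigma(A_1)q_\sigma(B_1)$.
\end{proof}

\subsection{The quadratic linking function}
We recall the quadratic refinement of the linking form of a closed spin 3-manifold $M$; compare \cite{Tur84}. Let $e\in H^2(M)$ be a torsion class. Choose a compact spin 4-manifold $W$ with boundary $M$ such that $e$ extends to $\tilde e\in H^2(W)$. Any simply connected $W$ will do. Lift $\tilde e$ to $e'\in H^2(W,M;\Q)$ and put
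\[
\ell_M(e):=\tfrac12\br{e'\cup\tilde e,[W,M]}\in\Q/\Z.
\]
The choice of $e'$ does not matter, because $e$ is rationally zero. Two choices of $(W,\tilde e)$ glue to a class on a closed spin 4-manifold, whose square is even, so this choice does not matter either. Clearly $\ell_M(je)=j^2\ell_M(e)$ for $j\in\Z$. Up to sign, $2\ell_M(e)$ is the value of the linking form on $(e,e)$.

Let $V_d^*:=\Hom(V_d,\Z_d)$, and let $\partial:H^1(M;\Z_d)\to H^2(M)$ be the Bockstein homomorphism. Define
\[
\Phi:\Os_3(V_d)\to\Map(V_d^*,\Q/\Z),\qquad\Phi[M,s,u](y):=\ell_M(\partial(y\circ u)).
\]
This expression is additive under disjoint union. If $(M,s,u)$ bounds, we can take $\tilde e$ to be a Bockstein and $e'=0$. So $\Phi$ is a well-defined homomorphism.

\begin{proposition}\label{prop:Phi}
The homomorphism $\Phi\eta_\sigma$ factors through an injective homomorphism on $H_1(\Gamma_g[d])$.
\end{proposition}
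\begin{proof}
For $\varphi\in\I_{g,1}$, the group $H^2(M_\varphi)$ is torsion-free, and so $\Phi\eta_\sigma(\varphi)=0$. Hence $\Phi\eta_\sigma$ factors through $H_1(\Gamma_g[d])$. It remains to show that its image has at least $|H_1(\Gamma_g[d])|$ elements.

Let $\varphi=t_C^d$ with $C$ non-separating. The torsion subgroup of $H_1(M_\varphi)$ is cyclic of order $d$ and is generated by $[C]$. A class in $H^1(M_\varphi;\Z_d)$ has zero Bockstein exactly when it vanishes on $[C]$. Thus $\partial(y\circ u_\varphi)=y(C)e_0$, where $e_0$ generates the torsion subgroup of $H^2(M_\varphi)$, and
\[
\Phi\eta_\sigma(t_C^d)(y)=y(C)^2\,\ell_{M_\varphi}(e_0).
\]
The linking form is nondegenerate, so $2\ell_{M_\varphi}(e_0)$ has order $d$. For even $d$, it follows that $\ell_{M_\varphi}(e_0)$ has order $2d$. Hence, for every primitive $x\in H$, the image of $\Phi\eta_\sigma$ contains the function $y(x)^2/(2d)$ if $d$ is even, and the function $y(x)^2/d$ if $d$ is odd.

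Take for $x$ the members $x_i$ of a basis of $H$ and the sums $x_i+x_j$, and write $y_i:=y(x_i)$. For even $d$ we obtain the functions $y_i^2/(2d)$ and $y_iy_j/d$ for $i<j$. Evaluating them on the dual basis and on sums of two of its members shows that they generate $\Z_{2d}^n\oplus\Z_d^{\binom n2}$. For odd $d$ we obtain $y_i^2/d$ and $2y_iy_j/d$, which generate $\Z_d^{n+\binom n2}$. Theorem \ref{thm:sato} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:kernel}}\label{sec:kernel}
We bound $\Ker\iota$ from above and from below, and then deduce the theorem and its consequences. Throughout this section, $\Gamma$ has finite index in $\Sp(2g;\Z)$.

\subsection{Upper bound of $\Ker\iota$}
\begin{lemma}\label{lem:upper}
Let $\Gamma\subset\Gamma_g[2]$ and $x\in H_1(\I_{g,1})_\Gamma$. If $\bar k\iota(x)=0$ and $\beta\iota(x)=0$, then $x\in\br1$. In particular, $\Ker\iota\subset\br1$ for $r=1$.
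\end{lemma}
\begin{proof}
By Lemma \ref{lem:k}, $\tau(x)$ vanishes in $(\Lambda^3H)_\Gamma$. So $x\in B^2$ by Lemma \ref{lem:coinv}(2). By Lemma \ref{lem:R}(2), the equation $\beta\iota(x)=0$ says that $x$ is a constant function.
\end{proof}

\subsection{Lower bound of $\Ker\iota$}
Pulling back the universal cover of $\Sp(2g;\mathbf R)$ gives a central extension
\[
0\to\Z\to\widetilde{\Sp}(2g;\Z)\to\Sp(2g;\Z)\to1.
\]
Let $\lambda\in H^2(\Sp(2g;\Z))$ be its class. Up to sign, $\lambda$ is the first Chern class of the Hodge bundle, and Meyer's cocycle represents $\pm4\lambda$ \cite{Mey,Tur87}.

\begin{theorem}[Deligne \cite{Del}]\label{thm:deligne}
For $g\ge2$, every finite index subgroup of $\widetilde{\Sp}(2g;\Z)$ contains the central subgroup $2\Z$.
\end{theorem}

\begin{lemma}\label{lem:two}
There is a class $z\in H_2(\Gamma)$ with $\lambda(z)=2$.
\end{lemma}
\begin{proof}
Let $\tilde\Gamma$ be the preimage of $\Gamma$ in $\widetilde{\Sp}(2g;\Z)$. The five-term sequence of this central extension contains
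\[
H_2(\Gamma)\xrightarrow{\pm\lambda}\Z\to H_1(\tilde\Gamma).
\]
By Theorem \ref{thm:deligne}, the element $2\in\Z$ dies in every finite quotient of $H_1(\tilde\Gamma)$. The group $H_1(\tilde\Gamma)$ is finitely generated and abelian, hence residually finite. So $2$ dies in $H_1(\tilde\Gamma)$ itself.
\end{proof}

\begin{proposition}\label{prop:delta}
Let $\Gamma\subset\Gamma_g[2]$ and $r=0,1$. Then $\lambda(H_2(\Gamma))=2\Z$, and the map $\delta$ in \eqref{five} is given by
\[
\delta(z)=\frac{\lambda(z)}2\cdot1.
\]
\end{proposition}
\begin{proof}
First let $r=1$. Let $E$ be the set $\Z_{16}\times\Gamma$ with the product
\[
(a,X)(b,Y):=(a+b-m(X,Y),\,XY).
\]
It is a central extension of $\Gamma$. By \eqref{cob}, the map $\varphi\mapsto(R_\sigma(\varphi),\rho\varphi)$ is a homomorphism $\M_{g,1}(\Gamma)\to E$ that covers the identity of $\Gamma$. Naturality of the five-term sequence gives
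\[
R_\sigma(\delta z)=\pm\br{m,z}=\pm4\lambda(z)\in\Z_{16}.
\]
By Lemma \ref{lem:upper}, $\delta z$ is $0$ or $1$. By Lemma \ref{lem:R}(2), the left side is $0$ or $8$ accordingly. Hence $\lambda(z)$ is even and the formula holds. Lemma \ref{lem:two} now gives $\lambda(H_2(\Gamma))=2\Z$. The formula for $r=0$ follows by naturality for $\M_{g,1}(\Gamma)\to\M_g(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
(2) By Proposition \ref{prop:delta}, the image of $\delta$ is $\br1$. The rest follows from \eqref{five} and Lemma \ref{lem:coinv}(2).

(1) Applying (2) to $\Gamma\cap\Gamma_g[2]$ gives $\iota(1)=0$. Let $r=1$ and $x\in\Ker\iota$. The map $2k$ induces a homomorphism $\M_{g,1}(\Gamma)\to(\Lambda^3H)_\Gamma$, so $\tau(2x)=0$. Then $2x$ lies in the image of $B^2$, and $4x=0$. By naturality of $\delta$, the kernel for $r=0$ is a quotient of the kernel for $r=1$.

(3) We start with $\Gamma=\Gamma_g[4]$ and $r=1$. By Lemma \ref{lem:upper} and (2), the triple $(\rho_*,\bar k,\beta)$ is injective on $H_1(\M_{g,1}[4])$. We have $4\bar k=0$ by Lemma \ref{lem:coinv}(3). In $H_1(\M_{g,1}[2])$, the image of $\I_{g,1}$ is killed by $2$ (Lemma \ref{lem:coinv}), and $[t_C^4]=2[t_C^2]$ is killed by $4$ (Theorem \ref{thm:sato}). So $4\beta=0$ on $H_1(\M_{g,1}[4])$ by \eqref{gens}.

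Now $H_1(\Gamma_g[4])$ is a direct sum of cyclic groups of orders $4$ and $8$. By the last paragraph, any lift of a generator of one of these summands has the same order as that generator. Hence the sequence splits for $\Gamma_g[4]$. In particular, there is a homomorphism $\nu:H_1(\M_{g,1}[4])\to B^2/\br1$ such that $\nu\iota$ is the projection on $B^2$.

For any $\Gamma\subset\Gamma_g[4]$, the pair $(\bar k,\nu)$ is defined on $H_1(\M_{g,1}(\Gamma))$. It maps the image of $\iota$ isomorphically onto $(\Lambda^3H)_\Gamma\oplus B^2/\br1$, so the sequence splits for $r=1$. A section for $r=1$, composed with $H_1(\M_{g,1}(\Gamma))\to H_1(\M_g(\Gamma))$, is a section for $r=0$.
\end{proof}

\subsection{A subgroup with a larger kernel}
\begin{proposition}\label{prop:example}
Let $r=1$. There is a subgroup $\Gamma$, containing $\Gamma_g[2]$ with index $4$, for which $\Ker\iota\ne\br1$.
\end{proposition}
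\begin{proof}
Let $h\in\Sp(2g;\Z)$ send $A_2$ to $A_1+A_2$ and $A_3$ to $A_2+A_3$, fix the other $A_i$, and preserve the span of the $B_i$. Let $\Gamma$ be generated by $h$ and $\Gamma_g[2]$. Choose $f,\epsilon\in\M_{g,1}(\Gamma)$ with $\rho f=h$ and $\rho\epsilon=-1$. The commutator $\psi=f\epsilon f^{-1}\epsilon^{-1}$ lies in $\I_{g,1}$, and $\iota[\psi]=0$. It suffices to show that $\tau(\psi)\ne0$ in $(\Lambda^3H)_\Gamma$.

Let $N$ be the maximal 2-step nilpotent quotient of $\pi_1(\Sigma_{g,1})$. It is a central extension of $H$ by $\Lambda^2H$. For $x\in H$ with a lift $\tilde x\in N$, put $s_\epsilon(x):=\tilde x\,\epsilon(\tilde x)\bmod2$. This is a well-defined map $V_2\to\Lambda^2V_2$ that satisfies
\begin{equation}\label{quad}
s(x+y)=s(x)+s(y)+x\wedge y.
\end{equation}
By definition, $\tau(\psi)\in\Lambda^3H\subset\Hom(H,\Lambda^2H)$ sends $x$ to $\psi(\tilde x)\tilde x^{-1}$. So, modulo 2,
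\[
\tau(\psi)=s_{\psi\epsilon}-s_\epsilon=h\,s_\epsilon h^{-1}-s_\epsilon.
\]
Suppose that $\tau(\psi)$ vanishes in the coinvariants. Then this difference equals $hlh^{-1}-l$ for some linear map $l:V_2\to\Lambda^2V_2$. Hence $s:=s_\epsilon-l$ commutes with $h$ and satisfies \eqref{quad}.

The span $U\subset V_2$ of $A_1,A_2,A_3$ has an $h$-invariant complement. After restricting and projecting, we may assume that $s$ maps $U$ to $\Lambda^2U$. Put $T:=h-1$ on $\Lambda^2U$, so that $T^3=0$. By \eqref{quad},
\[
Ts(A_1)=0,\quad Ts(A_2)=s(A_1)+A_1\wedge A_2,\quad Ts(A_3)=s(A_2)+A_2\wedge A_3.
\]
Thus $T^2s(A_2)=0$, and $0=T^3s(A_3)=T^2(A_2\wedge A_3)=A_1\wedge A_2$. This is a contradiction.
\end{proof}

\subsection{Signatures, Picard groups and residual finiteness}\label{sub:cons}
Putman \cite{Put12} proved the next two corollaries for $\M_g[d]$ with $d\equiv2\bmod4$ and $g\ge5$.

\begin{corollary}\label{cor:sign}
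Let $g\ge3$, $r=0,1$ and $\Gamma\subset\Gamma_g[2]$. Then $\lambda(H_2(\M_{g,r}(\Gamma)))=4\Z$. The signatures of $\Sigma_g$-bundles over closed oriented surfaces with monodromy in $\M_g(\Gamma)$ are exactly the multiples of $16$.
\end{corollary}
\begin{proof}
By \eqref{five} and Proposition \ref{prop:delta}, the image of $H_2(\M_{g,r}(\Gamma))$ in $H_2(\Gamma)$ is $\lambda^{-1}(4\Z)$, and $\lambda$ takes the value $4$ on it. Every class $z\in H_2(\M_g(\Gamma))$ comes from a bundle, whose signature is $\pm4\lambda(z)$.
\end{proof}

\begin{corollary}
Let $g\ge5$, and let $d\ge4$ be even. The Picard group of the moduli space of smooth genus $g$ curves with level $d$ structure is isomorphic, by the first Chern class, to
\[
H^2(\M_g[d])\cong\Z\oplus\Hom(H_1(\M_g[d]),\Q/\Z).
\]
Modulo torsion, the Hodge line bundle is four times a generator.
\end{corollary}
\begin{proof}
We use four facts from \cite[Sections 1 and 2]{Put12}, which are stated there without the hypothesis $4\nmid d$. The map $c_1$ is injective (Hain). The group $H^2(\M_g[d])$ has rank one (Putman). Its torsion subgroup lies in the image of $c_1$. Finally, there is an algebraic line bundle $\xi$ whose fourth power is the Hodge line bundle modulo torsion (Farkas). By Corollary \ref{cor:sign}, $c_1(\xi)$ maps $H_2(\M_g[d])$ onto $\Z$. So it generates $H^2(\M_g[d])$ modulo torsion.
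\end{proof}

Nowak \cite{Nowak} used Deligne's theorem to show that quotients of the mapping class group in which the Torelli group becomes nilpotent of class at least two are not residually finite. We obtain the case of class one.

\begin{corollary}
For $g\ge3$ and $r=0,1$, the intersection of all finite index subgroups of $G:=\M_{g,r}/[\I_{g,r},\I_{g,r}]$ is $\br1\cong\Z_2$.
\end{corollary}
\begin{proof}
Let $G'\subset G$ be normal of finite index, and put $\Gamma:=\rho(G')$. The image of $\M_{g,r}(\Gamma)$ in $G/G'$ equals that of $\I_{g,r}$, so it is abelian. By Theorem \ref{thm:kernel}(1), $G'$ contains $\br1$. Conversely, the commutator subgroups of the $\M_{g,r}[d]$ with $d$ even have finite index. By Theorem \ref{thm:kernel}(2) and Lemma \ref{lem:coinv}, their images in $G$ intersect in $\br1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
We show that $\eta_\sigma$ is injective on $H_1(\M_{g,1}[d])$, and then compare orders. Equivariance was proved in Subsection \ref{sub:eta}.

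\subsection{Injectivity of $\eta_\sigma$}
We use Johnson's description of $\tau$ by mapping tori \cite{J83}; see also \cite{Hain,Heap}. For $\varphi\in\I_{g,1}$, the projection $H_1(M_\varphi)=H\oplus H_1(S^1)\to H$ gives a map $M_\varphi\to K(H,1)$. It sends the fundamental class to $\pm\tau(\varphi)\in\Lambda^3H=H_3(H)$.

\begin{proposition}\label{prop:inj}
The homomorphism $\eta_\sigma:H_1(\M_{g,1}[d])\to\Os_3(V_d)$ is injective.
\end{proposition}
\begin{proof}
Suppose that $\eta_\sigma(a)=0$. By Proposition \ref{prop:Phi}, $a$ vanishes in $H_1(\Gamma_g[d])$. So $a$ is represented by some $\varphi\in\I_{g,1}$.

For $y_1,y_2,y_3\in V_d^*$, the cup product of the three classes $y_i\circ u_\varphi$ vanishes on $[M_\varphi]$, because $(M_\varphi,u_\varphi)$ bounds. Hence $\tau(\varphi)\in d\Lambda^3H$. By Lemma \ref{lem:coinv}(3), we get $a=\iota(b)$ for some $b\in B^2$.

If $d$ is odd, then $2a=0$ in a group of odd order (Theorem \ref{thm:sato}), and so $a=0$. Let $d$ be even, and choose $\psi\in\I_{g,1}$ representing $b$. Then $(M_\psi,\theta(\sigma),u_\psi)$ bounds a triple $(W,s,u)$. By \eqref{affine}, for each $y\in\Hom(V_d,\Z_2)$ the spin manifold $(W,s+y\circ u)$ has boundary $(M_\psi,\theta(\sigma+y))$. So $8b(\sigma+y)=\Sign W\in\Z_{16}$ for all $y$, by Lemma \ref{lem:R}(2). Thus $b$ is constant, and $a=0$ by Theorem \ref{thm:kernel}(1).
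\end{proof}

\subsection{Upper bound of the order $|\Os_3(V_d)|$}
By the K\"unneth formula, $H_3(V_d)\cong\Z_d^{n+\binom n2+\binom n3}$. For odd $d$, this is the group $\Os_3(V_d)$, and its order equals $|H_1(\M_{g,1}[d])|$ by Theorem \ref{thm:sato}.

For even $d$, the Atiyah--Hirzebruch spectral sequence gives
\begin{align*}
|\Os_3(V_d)|&\le|H_3(V_d)|\,|H_2(V_d;\Z_2)|\,|H_1(V_d;\Z_2)|\\
&=d^{n+\binom n2+\binom n3}\cdot2^{n+\binom n2}\cdot2^n.
\end{align*}
On the other hand, Theorem \ref{thm:kernel}(2), Theorem \ref{thm:sato} and Lemma \ref{lem:coinv}(3) show that
\begin{equation}\label{order}
|H_1(\M_{g,r}[d])|=2^n\,d^{\,n+\binom n2+\rank\Lambda_{g,r}}\,|B^2_{g,r}/\br1|\qquad(r=0,1).
\end{equation}
Since $|B^2/\br1|=2^{n+\binom n2}$, this number equals the upper bound when $r=1$. By Proposition \ref{prop:inj}, $\eta_\sigma$ is therefore an isomorphism for every $d$.

\subsection{The closed surface}
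The kernel of the surjection $\M_{g,1}[d]\to\M_g[d]$ is the fundamental group of the unit tangent bundle $U\Sigma_g$ \cite[Section 4.2]{FM}. It remains to show that $\eta_\sigma$ maps this kernel onto $L_g$.

An element $\varphi$ of the kernel is the end of an isotopy of $\Sigma_g$ that moves $D$ along a loop $\tilde\gamma$ in $U\Sigma_g$. Let $\gamma$ be the underlying loop in $\Sigma_g$. The isotopy identifies $M_\varphi$ with $\Sigma_g\times S^1$, and the core of $D\times S^1$ becomes homologous to $[S^1]\pm[\gamma]$. Hence $u_\varphi=u_x$ with $x=\mp[\gamma]$, and every $x\in V_d$ occurs. For odd $d$ there is nothing more to check.

For even $d$, the spin structure $\theta(\sigma)$ restricts to $\sigma$ on the fiber, so it equals $\sigma\times s$ for some $s\in\spin(S^1)$. Multiplying $\tilde\gamma$ by a fiber of $U\Sigma_g$ adds a full twist to the framing of $D\times S^1$. This changes $s$ and keeps $x$. So all pairs $(s,x)$ occur, and Theorem \ref{thm:main} is proved. \qed

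\section{Proof of Theorem \ref{thm:cyclic}}\label{sec:cyclic}
For $r\le1$ and odd $d$, the statement is part of Theorem \ref{thm:sato}. For $r\le1$ and $4\mid d$, Theorem \ref{thm:kernel}(3) gives
\[
H_1(\M_{g,r}[d])\cong H_1(\Gamma_g[d])\oplus(\Lambda_{g,r}\otimes\Z_d)\oplus B^2_{g,r}/\br1,
\]
which is the stated group. Two cases remain.

\subsection{The abelianization for $d\equiv2\bmod4$}
We first treat $\M_g[2]$, for which Sato \cite{Sato08} gave generators and relations of the abelianization. Put
\[
G:=H_1(\M_{g,1}[2])\cong\Z_8^n\oplus\Z_4^{\binom n2}\oplus\Z_2^{\binom n3}.
\]
The image of $\I_{g,1}$ in $G$ is $K=B^3/\br1$. A comparison of orders shows that $K=\{a\in G\mid2a=0\}$. Since $\bar k$ kills $2G$, we have $K\cap2G\subset B^2/\br1$. Both groups have order $2^{n+\binom n2}$, so they are equal.

By \eqref{gens}, $4G$ is generated by the elements $4[t_C^2]$, which lie in $K\cap2G$. By Lemma \ref{lem:R}, each of them is the class of a function of $q_\sigma(C)$ alone. Hence $4G\subset B^1/\br1$.

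By Theorem \ref{thm:kernel}(2), $H_1(\M_g[2])=G/J$, where $J\cong\alpha B^1$ is the image of $\alpha B^1$ in $K$. We have $|J|=2^{n+1}$, $J\cap2G=\br\alpha$ and $J\cap4G=0$. Write $G/J\cong\Z_8^a\oplus\Z_4^b\oplus\Z_2^c$. The orders of $4(G/J)$, $2(G/J)$ and $G/J$ give
\[
a=n,\qquad 2a+b=2n+\tbinom n2-1,\qquad 3a+2b+c=2n+2\tbinom n2+\tbinom n3-1.
\]
Thus $b=\binom n2-1$ and $c=\binom n3-n+1$, as claimed.

Now let $d=2e$ with $e\ge3$ odd, and let $r=0,1$. The quotients $\M_{g,r}[2]/\M_{g,r}[d]\cong\Sp(2g;\Z_e)$ and $\M_{g,r}[e]/\M_{g,r}[d]\cong\Sp(2g;\Z_2)$ are perfect. So both components of the natural map
\[
H_1(\M_{g,r}[d])\to H_1(\M_{g,r}[2])\oplus H_1(\M_{g,r}[e])
\]
are surjective. The two summands have coprime orders, so the map itself is surjective. Its source and target have the same order by \eqref{order} and Theorem \ref{thm:sato}. Hence it is an isomorphism, which gives the stated groups.

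\subsection{Several boundary components}
For $r\ge1$, capping one boundary circle gives the exact sequence
\[
1\to\pi_1(U\Sigma_{g,r})\to\M_{g,r+1}[d]\to\M_{g,r}[d]\to1
\]
\cite[Section 4.2]{FM}. It splits, since the capping disk can be placed in a collar of another boundary circle. Therefore
\[
H_1(\M_{g,r+1}[d])\cong H_1(\M_{g,r}[d])\oplus Y,\qquad Y:=H_1(U\Sigma_{g,r})_{\M_{g,r}[d]}.
\]
We must show that $Y\cong V_d\oplus\Z_{\gcd(2,d)}$.

Let $z\in H_1(U\Sigma_{g,r})$ be the class of the fiber, and let $\vec C$ be the class of the tangent lift of an oriented simple closed curve $C$. We use two standard formulas \cite{HJ}. First, $t_C(v)=v\pm(v\cdot C)\vec C$, where the sign is fixed and $v\cdot C$ is computed after projecting $v$ to the surface. Second, if $C_1,\dots,C_l$ form the oriented boundary of a subsurface $S$, then $\sum\vec C_i=\chi(S)z$.

Let $C,C'$ be disjoint non-separating curves with $[C]+[C']=0$ in $H$. Then $t_Ct_{C'}^{-1}\in\M_{g,r}[d]$, and the first formula gives $\vec C+\vec C'=0$ in $Y$. If $C$ and $C'$ bound a subsurface of genus one, we get $2z=0$ in $Y$. If they bound a pair of pants together with a boundary circle $c$ of $\Sigma_{g,r}$, we get $\vec c+z=0$ in $Y$. The classes $\vec c+z$ generate the kernel of the surjection $H_1(U\Sigma_{g,r})\to H_1(U\Sigma_g)$. So $Y$ is the group of coinvariants of $N:=H_1(U\Sigma_g)/\br{2z}$. Since $z$ has order $2g-2$ in $H_1(U\Sigma_g)$, the module $N$ is an extension of $H$ by $\br z\cong\Z_2$. Note also that $H_{\Gamma_g[d]}=V_d$.

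A spin structure gives a homomorphism $N\to\Z_2$ that is nonzero on $z$ \cite{J80s}. For even $d$ it is invariant under $\M_{g,r}[d]$. Then $N\cong H\oplus\Z_2$ as modules, and $Y\cong V_d\oplus\Z_2$.

For odd $d$, the element $t_C^d$ gives $d\vec C=0$ in $Y$ for every non-separating curve $C$. A pair of pants bounded by three such curves gives $dz=0$. Hence $z=0$ and $Y\cong V_d$. This completes the proof of Theorem \ref{thm:cyclic}. \qed

\end{document}
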